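\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{tikz}
\usetikzlibrary{shapes.misc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\renewcommand{\qedsymbol}{$\dashv$}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\pcf}{\mathrm{pcf}}
\newcommand{\Rm}{\mathrm{R}^-}
\newcommand{\THyp}{\mathrm{TH}}

\begin{document}
\title{Chang's Conjecture and the Power of $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shelah proved that $2^{\aleph_\omega}<\aleph_{\omega_4}$ if $\aleph_\omega$ is a strong limit cardinal. We show that Chang's Conjecture lowers this bound to $\aleph_{\omega_3}$. In fact, if $\cf([\aleph_\omega]^{\aleph_0},\subseteq)\geq\aleph_{\omega_3}$, then there are $\aleph_2$ eventually different functions from $\omega_1$ to $\omega$. The proof goes through a weak form of simultaneous stationary reflection. The same principle implies that almost all points of cofinality $\omega_3$ in a scale are good and that there is no transitive, normal, uniform $\omega$-covering matrix for $\omega_3$. At $\omega_2$, we show that the principle can fail alongside Chang's Conjecture, and that such a matrix can exist.
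\end{abstract}
\maketitle

\section{Introduction}

Several of the central ZFC theorems about singular cardinals take effect only at $\omega_4$. The best known is Shelah's theorem that $2^{\aleph_\omega}<\aleph_{\omega_4}$ if $\aleph_\omega$ is a strong limit cardinal \cite{shelah}, and the question of what happens at $\omega_3$ is as old as the theorem (see \cite{skeptics}). Similarly, almost all points of cofinality at least $\omega_4$ in a scale of length $\aleph_{\omega+1}$ are good, while the cofinalities $\omega_2$ and $\omega_3$ remain open. This is why it is not known whether $\aleph_{\omega+1}$ can become $\aleph_2$ or $\aleph_3$ in an outer model (see \cite{cummings}).

One can ask which properties of $\omega_1$ and $\omega_2$ improve these theorems. At $\aleph_{\omega_1}$ there is a classical answer. Magidor \cite{magidor} showed that, under Chang's Conjecture, $2^{\aleph_{\omega_1}}<\aleph_{\omega_2}$ if $\aleph_{\omega_1}$ is a strong limit, but his argument needs uncountable cofinality. For countable cofinality, Sharon and Viale \cite{sharonviale} combined simultaneous stationary reflection with the covering matrices of \cite{viale}. They showed that $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_2,\aleph_1)$ yields a transitive, normal, uniform $\omega$-covering matrix for $\omega_2$, and that MM forbids such a matrix. Lambie-Hanson \cite{lh1} used square sequences to build $\kappa$-covering matrices for $\kappa^+$ with the same three properties, and he returned to $\omega$-covering matrices for $\omega_2$ in \cite{lh2}.

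Our main result is that Chang's Conjecture improves Shelah's bound: it implies $\cf([\aleph_\omega]^{\aleph_0},\subseteq)<\aleph_{\omega_3}$, and so $2^{\aleph_\omega}<\aleph_{\omega_3}$ if $\aleph_\omega$ is a strong limit (Theorem \ref{main} and Corollary \ref{maincor}). No assumption is made on the size of the continuum, and an $\omega_2$-saturated ideal on $\omega_1$ gives the same conclusion. We first isolate a weakening of the reflection principle used in \cite{sharonviale} and \cite{lh1} and prove that its failure at $\omega_3$ produces $\aleph_2$ eventually different functions from $\omega_1$ to $\omega$. We then apply the principle to pcf theory, to scales and to covering matrices. Finally, we show that Chang's Conjecture does not give the principle at $\omega_2$, and that a transitive, normal, uniform $\omega$-covering matrix for $\omega_2$ is consistent relative to ZFC. Thus $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_2,\aleph_1)$ cannot be refuted by ruling out such matrices. We do not decide whether this Chang conjecture is consistent, nor whether the bound $\aleph_{\omega_3}$ holds in ZFC.

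We follow \cite{jech} for undefined notions. For a set of ordinals $A$, we write $\otp(A)$ for its order type and $A'$ for the set of nonzero $\alpha<\sup(A)$ with $\sup(A\cap\alpha)=\alpha$. We say that $A$ \emph{reflects} at an ordinal $\gamma$ of uncountable cofinality if $A\cap\gamma$ is stationary in $\gamma$, and we let $S^\lambda_\mu=\{\alpha<\lambda\mid\cf(\alpha)=\mu\}$. For functions on $\omega$, the relations $<^*$ and $\leq^*$ are $<$ and $\leq$ at almost all (that is, all but finitely many) coordinates. The relation $(\lambda,\kappa)\twoheadrightarrow(\lambda',\kappa')$ means that every structure on $\lambda$ in a countable language has an elementary substructure $M$ with $|M|=\lambda'$ and $|M\cap\kappa|=\kappa'$. \emph{Chang's Conjecture} is $(\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_1,\aleph_0)$.

\section{Reflection and Transversals}

In the notation of \cite{lh1}, $\mathrm{R}(\lambda,\omega)$ says that $\lambda$ has a stationary subset $S$ such that any countably many stationary subsets of $S$ reflect at a common point. We will ask for much less.

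\begin{definition}
Let $\kappa$ be an infinite cardinal, and let $\lambda>\kappa^+$ be regular. $\Rm(\lambda,\kappa)$ is the following statement. For every family $\{T_k\mid k<\kappa\}$ of subsets of $\lambda$, there is $\gamma<\lambda$ with $\cf(\gamma)>\kappa$ such that, for unboundedly many $\beta<\lambda$, every $T_k$ that has $\beta$ as an element reflects at $\gamma$.
\end{definition}

\begin{proposition}
$\mathrm{R}(\lambda,\omega)$ implies $\Rm(\lambda,\omega)$.
\end{proposition}

\begin{proof}
Let $S$ witness $\mathrm{R}(\lambda,\omega)$. Given $\{T_k\mid k<\omega\}$, find $\gamma$ at which all of the stationary sets of the form $T_k\cap S$ reflect. Only nonstationarily many $\beta\in S$ belong to one of the remaining sets $T_k$.
\end{proof}

It will be convenient to work with a dual formulation.

\begin{definition}
Let $\vec a=\langle a_\alpha\mid\alpha<\lambda\rangle$ be a sequence of subsets of a set $X$. A set $u\subseteq X$ is \emph{small} (for $\vec a$) if $\{\beta<\lambda\mid a_\beta\subseteq u\}$ is bounded in $\lambda$.
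\end{definition}

Note that subsets of small sets are small.

\begin{lemma}\label{dual}
The following are equivalent.
\begin{enumerate}
\item $\Rm(\lambda,\kappa)$ fails.
\item There is a sequence $\langle a_\alpha\mid\alpha<\lambda\rangle$ of subsets of a set of size at most $\kappa$ such that every $\gamma<\lambda$ with $\cf(\gamma)>\kappa$ has a club subset $E$ for which $\bigcup_{\alpha\in E}a_\alpha$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2), we may assume that each $a_\alpha$ is a subset of $\kappa$. Such sequences correspond to families $\{T_k\mid k<\kappa\}$ by the rule that $k\in a_\alpha$ if and only if $\alpha\in T_k$. Suppose $\cf(\gamma)>\kappa$, and let $u_\gamma$ be the set of $k$ such that $T_k$ reflects at $\gamma$. Then $u_\gamma\subseteq\bigcup_{\alpha\in E}a_\alpha$ for every club $E\subseteq\gamma$. Equality holds if $E$ is disjoint from every $T_k$ that does not reflect at $\gamma$, and there is such an $E$ because $\cf(\gamma)>\kappa$. So both statements say that, for some family, all of the sets $u_\gamma$ are small.
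\end{proof}

We next recall the classical transversal hypothesis.

\begin{definition}
For an infinite cardinal $\kappa$, $\THyp(\kappa)$ is the statement that there are $\kappa^{++}$ functions from $\kappa^+$ to $\kappa$, any two of which agree only on a bounded subset of $\kappa^+$.
\end{definition}

The following is well known.

\begin{proposition}\label{noth}
Each of the following implies that $\THyp(\kappa)$ fails.
\begin{enumerate}
\item $(\kappa^{++},\kappa^+)\twoheadrightarrow(\kappa^+,\kappa)$.
\item There is a proper, $\kappa^+$-complete, $\kappa^{++}$-saturated ideal on $\kappa^+$ containing all singletons.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\langle h_\beta\mid\beta<\kappa^{++}\rangle$ witnesses $\THyp(\kappa)$. For $\beta\neq\beta'$, choose $b(\beta,\beta')<\kappa^+$ above every point at which $h_\beta$ and $h_{\beta'}$ agree.

Under (1), there is $M\subseteq\kappa^{++}$ closed under $b$ with $|M|=\kappa^+$ and $|M\cap\kappa^+|=\kappa$. If $\eta<\kappa^+$ is above $M\cap\kappa^+$, then $\beta\mapsto h_\beta(\eta)$ is an injection from $M$ into $\kappa$, which is impossible.

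Under (2), each $h_\beta$ is constant on a positive set, and $\kappa^{++}$ of these constants are equal. The corresponding positive sets have pairwise bounded intersections, contradicting saturation.
\end{proof}

The combinatorial part of Shelah's proof of his bound amounts to a ZFC proof of $\Rm(\kappa^{+4},\kappa)$; the exposition in \cite{golshani} presents the case $\kappa=\omega$ in nearly this form. One builds a continuous sequence of length $\kappa^{+3}$, at each step passing the bounds of all small unions predicted by a club guessing sequence on $S^{\kappa^{+3}}_{\kappa^+}$. A correct guess then gives a strictly increasing $\kappa^+$-sequence of subsets of $\kappa$. One cardinal lower, this would require guessing clubs in $\kappa^{++}$ by sets of order type $\kappa^+$, which Shelah's club guessing theorem does not provide.

We keep his construction, and his method of correcting a guess by intersecting it with earlier counterexamples. The difference is that we run the construction $\kappa^+$ times and, in each run, guess only sets of size at most $\kappa$. No single run needs to succeed, but each individual guess is correct in club many runs.

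\begin{theorem}\label{core}
If $\THyp(\kappa)$ fails, then $\Rm(\kappa^{+3},\kappa)$ holds.
\end{theorem}

\begin{proof}
Let $\lambda=\kappa^{+3}$, and suppose that $\Rm(\lambda,\kappa)$ fails. By Lemma \ref{dual}, fix a sequence $\langle a_\alpha\mid\alpha<\lambda\rangle$ of subsets of $\kappa$ and, for each $\gamma\in S^\lambda_{\kappa^{++}}$, a club $E_\gamma\subseteq\gamma$ such that $\bigcup_{\alpha\in E_\gamma}a_\alpha$ is small. For $0<\beta<\kappa^{++}$, fix a surjection $e_\beta:\kappa^+\to\beta$, and let $e_0=\emptyset$.

By recursion on $\delta<\kappa^+$, we define a strictly increasing, continuous function $\pi_\delta:\kappa^{++}\to\lambda$, sets $u^\delta_\beta\subseteq\kappa$ for $\beta<\kappa^{++}$, and a club $K_\delta\subseteq\kappa^{++}$. Suppose $K_\zeta$ has been defined for all $\zeta<\delta$. Let $D_\delta=\bigcap_{\zeta<\delta}K_\zeta$, where $D_0=\kappa^{++}$. Let $\pi_\delta(0)=0$, and take suprema at limit ordinals. Given $\pi_\delta\restriction(\beta+1)$, let
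\[
u^\delta_\beta=\bigcup\{a_{\pi_\delta(\xi)}\mid\xi\in D_\delta\cap e_\beta[\delta]\}.
\]
Choose $\pi_\delta(\beta+1)$ above $\pi_\delta(\beta)$ and below $\lambda$, large enough that
\begin{equation}\label{jump}
\text{if $u^\delta_\beta$ is small, then $a_\alpha\not\subseteq u^\delta_\beta$ for all $\alpha\geq\pi_\delta(\beta+1)$.}
\end{equation}
This defines $\pi_\delta$. The ordinal $\gamma_\delta=\sup(\pi_\delta[\kappa^{++}])$ is in $S^\lambda_{\kappa^{++}}$, so $K_\delta=\pi_\delta^{-1}[E_{\gamma_\delta}]$ is a club in $\kappa^{++}$, and
\begin{equation}\label{smallclub}
\textstyle\bigcup\{a_{\pi_\delta(\xi)}\mid\xi\in K_\delta\}\text{ is small.}
\end{equation}
This completes the recursion. Let $D=\bigcap_{\delta<\kappa^+}K_\delta$, which is a club in $\kappa^{++}$.

\begin{claim}\label{claim1}
For each $\beta\in D'$, there is a club $c_\beta\subseteq\kappa^+$ such that $u^\delta_\beta$ is small for all $\delta\in c_\beta$.
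\end{claim}

\begin{proof}
Define $r:\kappa^+\to\kappa^+$ as follows. If $e_\beta(i)\notin D$, let $r(i)$ be the least $\zeta$ such that $e_\beta(i)\notin K_\zeta$. Otherwise, let $r(i)=0$. Let $c_\beta$ be the club of nonzero $\delta<\kappa^+$ such that $r[\delta]\subseteq\delta$.

Suppose $\delta\in c_\beta$ and $i<\delta$. If $e_\beta(i)\notin D$, then $e_\beta(i)\notin K_{r(i)}$, and $K_{r(i)}\supseteq D_\delta$ because $r(i)<\delta$. Therefore
\[
D_\delta\cap e_\beta[\delta]\subseteq D\subseteq K_\delta,
\]
and $u^\delta_\beta$ is small by (\ref{smallclub}).
\end{proof}

For $\beta\in D'$, let $s(\beta)=\min(D\setminus(\beta+1))$. We have $\pi_\delta(s(\beta))\geq\pi_\delta(\beta+1)$ for all $\delta$. So, by (\ref{jump}) and Claim \ref{claim1}, for each $\delta\in c_\beta$ we can choose
\[
k_\beta(\delta)\in a_{\pi_\delta(s(\beta))}\setminus u^\delta_\beta.
\]

\begin{claim}\label{claim2}
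If $\beta<\beta'$ are in $D'$, then $k_\beta(\delta)\neq k_{\beta'}(\delta)$ for all sufficiently large $\delta\in c_\beta\cap c_{\beta'}$.
\end{claim}

\begin{proof}
Since $\beta'\in D'$, we have $s(\beta)<\beta'$, so $s(\beta)=e_{\beta'}(i)$ for some $i<\kappa^+$. Let $\delta\in c_\beta\cap c_{\beta'}$ be above $i$. Since $D\subseteq D_\delta$, we have $s(\beta)\in D_\delta\cap e_{\beta'}[\delta]$. Hence $k_\beta(\delta)\in a_{\pi_\delta(s(\beta))}\subseteq u^\delta_{\beta'}$, whereas $k_{\beta'}(\delta)\notin u^\delta_{\beta'}$.
\end{proof}

It remains to fill the gaps in the clubs $c_\beta$. For each $\eta<\kappa^+$, fix an injection $\phi_\eta:(\eta+1)\times\kappa\to\kappa$. For $\beta\in D'$, define $h_\beta:\kappa^+\to\kappa$ by letting $h_\beta(\eta)=0$ if $\eta<\min(c_\beta)$ and, otherwise,
\[
h_\beta(\eta)=\phi_\eta(\delta,k_\beta(\delta)),\quad\text{where }\delta=\max(c_\beta\cap(\eta+1)).
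\]
Let $\beta<\beta'$ be in $D'$, and fix $\delta_0\in c_\beta\cap c_{\beta'}$ from which the conclusion of Claim \ref{claim2} holds. If $\eta\geq\delta_0$ and $h_\beta(\eta)=h_{\beta'}(\eta)$, then a single $\delta\geq\delta_0$ lies in $c_\beta\cap c_{\beta'}$ and satisfies $k_\beta(\delta)=k_{\beta'}(\delta)$. This contradicts the choice of $\delta_0$. Thus $\{h_\beta\mid\beta\in D'\}$ witnesses $\THyp(\kappa)$.
\end{proof}

\section{Possible Cofinalities}

For a set $\mathfrak a$ of regular cardinals, $\pcf(\mathfrak a)$ is the set of cofinalities of the ultraproducts $\prod\mathfrak a/U$. We call $\mathfrak a$ an \emph{interval} if it contains every regular cardinal lying between two of its elements. We need four theorems of Shelah \cite{shelah}. Proofs can be found in Sections 3, 6, 2 and 5 of \cite{abrahammagidor}, respectively.

\begin{fact}\label{pcffacts}
\begin{enumerate}
\item If $\mathfrak a$ is an interval and $|\mathfrak a|<\min(\mathfrak a)$, then $\pcf(\mathfrak a)$ is an interval. Its least element is $\min(\mathfrak a)$, and it has a greatest element.
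\item If $\mathfrak b$ is a set of regular cardinals and $|\mathfrak b|^+<\min(\mathfrak b)$, then there are sets $B_\mu\subseteq\mathfrak b$ for $\mu\in\mathfrak b$ (transitive generators) such that:
\begin{enumerate}
\item $\max\pcf(B_\mu)=\mu$;
\item if $U$ is an ultrafilter on $\mathfrak b$ and $\cf(\prod\mathfrak b/U)=\mu$, then $B_\mu\in U$;
\item if $\nu\in B_\mu$, then $B_\nu\subseteq B_\mu$.
\end{enumerate}
\item If $\mu$ is a singular cardinal of uncountable cofinality, then there is a club $C\subseteq\mu$ consisting of cardinals such that $\prod_{\nu\in C}\nu^+$ has true cofinality $\mu^+$ modulo the bounded ideal.
\item If $\delta$ is a countable limit ordinal, then
\[
\cf([\aleph_\delta]^{\aleph_0},\subseteq)=\max\pcf\{\aleph_{\alpha+1}\mid\alpha<\delta\}.
\]
\end{enumerate}
\end{fact}

The next proposition is the usual reduction of the pcf bound to a combinatorial statement.

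\begin{proposition}\label{reduction}
Suppose $\Rm(\lambda,\kappa)$ holds and $\mathfrak a$ is an interval with $|\mathfrak a|\leq\kappa$ and $\lambda^+<\min(\mathfrak a)$. Then $|\pcf(\mathfrak a)|<\lambda$.
\end{proposition}

\begin{proof}
Suppose $|\pcf(\mathfrak a)|\geq\lambda$. Let $\min(\mathfrak a)=\aleph_\sigma$, let $\mu_\alpha=\aleph_{\sigma+\alpha+1}$ for $\alpha<\lambda$, and let $\mathfrak b=\{\aleph_\sigma\}\cup\{\mu_\alpha\mid\alpha<\lambda\}$. Since $\lambda<\aleph_\sigma$, the set $\mathfrak b$ consists of the first $\lambda$ regular cardinals from $\aleph_\sigma$ on. So $\mathfrak a\subseteq\mathfrak b$ and, by Fact \ref{pcffacts}(1), $\mathfrak b\subseteq\pcf(\mathfrak a)$. Fix transitive generators $\langle B_\mu\mid\mu\in\mathfrak b\rangle$, and let
\[
a_\alpha=B_{\mu_\alpha}\cap\mathfrak a\qquad(\alpha<\lambda).
\]

We first show that each $a_\gamma$ is small. For every $\beta<\lambda$, there is an ultrafilter $U$ on $\mathfrak b$ with $\mathfrak a\in U$ and $\cf(\prod\mathfrak b/U)=\mu_\beta$. By (2b), $a_\beta\in U$, so $\mu_\beta\in\pcf(a_\beta)$. If $a_\beta\subseteq a_\gamma$, it follows that $\mu_\beta\in\pcf(B_{\mu_\gamma})$, and so $\beta\leq\gamma$ by (2a).

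Now let $\gamma<\lambda$ have uncountable cofinality. Apply Fact \ref{pcffacts}(3) to $\aleph_{\sigma+\gamma}$, whose successor is $\mu_\gamma$. After thinning out the resulting club, we have a club $E\subseteq\gamma$ such that $\prod_{\alpha\in E}\mu_\alpha$ has true cofinality $\mu_\gamma$ modulo the bounded ideal. The set $Z=\{\alpha\in E\mid\mu_\alpha\notin B_{\mu_\gamma}\}$ is bounded in $\gamma$. For otherwise some ultrafilter on $\mathfrak b$ would contain every final segment of $\{\mu_\alpha\mid\alpha\in Z\}$, and it would give cofinality $\mu_\gamma$ without containing $B_{\mu_\gamma}$, contrary to (2b).

Passing to a final segment of $E$, we may therefore assume that $\mu_\alpha\in B_{\mu_\gamma}$ for all $\alpha\in E$. By (2c), $\bigcup_{\alpha\in E}a_\alpha\subseteq a_\gamma$, so this union is small. By Lemma \ref{dual}, $\Rm(\lambda,\kappa)$ fails, a contradiction.
\end{proof}

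We can now prove the main theorem. The ZFC bound in this situation is $\kappa^{+3}$.

\begin{theorem}\label{main}
Suppose $\THyp(\kappa)$ fails. If $\mathfrak a$ is an interval of regular cardinals and $|\mathfrak a|\leq\kappa<\min(\mathfrak a)$, then $|\pcf(\mathfrak a)|\leq\kappa^{++}$.
\end{theorem}

\begin{proof}
Removing finitely many elements from $\mathfrak a$ removes only finitely many from $\pcf(\mathfrak a)$, so we may assume that $\min(\mathfrak a)>\kappa^{+4}$. Apply Theorem \ref{core} and Proposition \ref{reduction} with $\lambda=\kappa^{+3}$.
\end{proof}

\begin{corollary}\label{maincor}
Suppose that Chang's Conjecture holds, or that $\omega_1$ carries an $\omega_2$-saturated ideal, or merely that $\THyp(\omega)$ fails. Let $\delta$ be a countable limit ordinal.
\begin{enumerate}
\item $\cf([\aleph_\delta]^{\aleph_0},\subseteq)<\aleph_{\omega_3}$.
\item $\aleph_\delta^{\aleph_0}<\max\{\aleph_{\omega_3},(2^{\aleph_0})^+\}$.
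\item If $\aleph_\delta$ is a strong limit cardinal, then $2^{\aleph_\delta}<\aleph_{\omega_3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{noth}, $\THyp(\omega)$ fails in each case. Then $\pcf\{\aleph_{\alpha+1}\mid\alpha<\delta\}$ is an interval of size at most $\aleph_2$ that begins at $\aleph_1$, so its greatest element is below $\aleph_{\omega_3}$. This gives (1), by Fact \ref{pcffacts}(4). Part (2) follows because $\aleph_\delta^{\aleph_0}=2^{\aleph_0}\cdot\cf([\aleph_\delta]^{\aleph_0},\subseteq)$. In the situation of (3), $2^{\aleph_0}<\aleph_\delta$ and $2^{\aleph_\delta}=\aleph_\delta^{\aleph_0}$.
\end{proof}

If $2^{\aleph_0}\leq\aleph_2$, these conclusions already follow from Shelah's inequality $|\pcf(\mathfrak a)|\leq 2^{|\mathfrak a|}$. Chang's Conjecture, however, is preserved by c.c.c.\ forcing, so it places no upper bound on the continuum.

\section{Covering Matrices}

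We recall the relevant definitions, following \cite{lh1}.

\begin{definition}
Let $\lambda$ be a regular uncountable cardinal. An \emph{$\omega$-covering matrix for $\lambda$} is a family $\mathcal D=\{D(n,\gamma)\mid n<\omega,\ \gamma<\lambda\}$ such that:
\begin{enumerate}
\item for each $\gamma$, the sets $D(n,\gamma)$ are $\subseteq$-increasing in $n$ and have union $\gamma$;
\item if $\beta<\gamma$, then each $D(n,\beta)$ is contained in some $D(m,\gamma)$.
\end{enumerate}
It is \emph{transitive} if $\beta\in D(n,\gamma)$ implies $D(n,\beta)\subseteq D(n,\gamma)$. It is \emph{normal} if the order types of its entries are bounded below $\lambda$. It is \emph{uniform} if, for every limit $\gamma<\lambda$, some $D(n,\gamma)$ contains a club in $\gamma$.
\end{definition}

Note that (2) follows from (1) and transitivity.

\begin{definition}
Let $\vec f=\langle f_\alpha\mid\alpha<\delta\rangle$ be a $<^*$-increasing sequence of functions from $\omega$ to the ordinals, where $\delta$ is a limit ordinal.
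\begin{enumerate}
\item A function $g$ is an \emph{exact upper bound} for $\vec f$ if $f_\alpha<^*g$ for all $\alpha$ and, for every $h<^*g$, there is $\alpha$ with $h<^*f_\alpha$.
\item An ordinal $\gamma\leq\delta$ of uncountable cofinality is \emph{good} for $\vec f$ if $\vec f\restriction\gamma$ has an exact upper bound $g$ with $\cf(g(n))=\cf(\gamma)$ for almost all $n$.
\item $\vec f$ is \emph{club-bounded} if, for every $\gamma<\delta$ of uncountable cofinality, there are a club $E\subseteq\gamma$ and $\bar\gamma<\delta$ such that $\sup_{\alpha\in E}f_\alpha\leq^*f_{\bar\gamma}$. The supremum is taken pointwise.
\end{enumerate}
If $\mu$ is singular of countable cofinality, a \emph{scale for $\mu$} is a $<^*$-increasing, cofinal sequence of length $\mu^+$ in a product $\prod_{n<\omega}\mu_n$, where $\langle\mu_n\mid n<\omega\rangle$ is an increasing sequence of regular cardinals converging to $\mu$.
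\end{definition}

Shelah proved that every such $\mu$ has a scale \cite{shelah}. Every scale is club-bounded: if $E\subseteq\mu^+$ and $|E|<\mu$, then $\sup_{\alpha\in E}f_\alpha(n)<\mu_n$ for almost all $n$. We will also use the following theorem of Shelah (see \cite[Theorem 2.15]{abrahammagidor}).

\begin{fact}\label{eub}
Let $\lambda>\omega_1$ be regular, and let $\langle f_\alpha\mid\alpha<\lambda\rangle$ be $<^*$-increasing. Suppose that, whenever $\langle S_n\mid n<\omega\rangle$ is a sequence of countable sets of ordinals such that $n\mapsto\sup(S_n)$ is a $<^*$-upper bound for $\vec f$, there is $\alpha<\lambda$ such that $n\mapsto\min(S_n\setminus f_\alpha(n))$ is also a $<^*$-upper bound. Then $\vec f$ has an exact upper bound $g$ with $\cf(g(n))>\omega$ for almost all $n$.
\end{fact}

\begin{lemma}\label{values}
Suppose $g$ is an exact upper bound for $\vec f$ and $Y$ contains the ranges of cofinally many $f_\alpha$. Then $\cf(g(n))\leq|Y|$ for almost all $n$.
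\end{lemma}

\begin{proof}
Let $A=\{n\mid\cf(g(n))>|Y|\}$. Let $h(n)=\sup(Y\cap g(n))$ for $n\in A$, and let $h(n)=0$ otherwise. Then $h<^*g$, so $h<^*f_\alpha$ for some $\alpha$ such that $Y$ contains the range of $f_\alpha$. But $f_\alpha(n)\leq h(n)$ for almost all $n\in A$, so $A$ is finite.
\end{proof}

\begin{lemma}\label{good}
Suppose $\omega_1<\lambda<\aleph_\omega$ and $\Rm(\lambda,\omega)$ holds. If $\vec f=\langle f_\alpha\mid\alpha<\lambda\rangle$ is club-bounded, then $\lambda$ is good for $\vec f$. In particular, the union of the ranges of the $f_\alpha$ has size $\lambda$.
\end{lemma}

\begin{proof}
We check the hypothesis of Fact \ref{eub}. Given $\langle S_n\mid n<\omega\rangle$, consider the subsets
\[
a_\alpha=\{(n,\sigma)\mid\sigma\in S_n\text{ and }\sigma<f_\alpha(n)\}
\]
of the countable set $\bigcup_{n<\omega}\{n\}\times S_n$. By Lemma \ref{dual}, there is $\gamma<\lambda$ of uncountable cofinality such that $\bigcup_{\alpha\in E}a_\alpha$ is not small for any club $E\subseteq\gamma$. Choose $E$ and $\bar\gamma$ as in the definition of club-boundedness. Let $p(n)=\min(S_n\setminus f_{\bar\gamma}(n))$, which is defined for almost all $n$. For almost all $n$, we have $(n,p(n))\notin\bigcup_{\alpha\in E}a_\alpha$. This union contains $a_\beta$ for unboundedly many $\beta$, and each such $\beta$ satisfies $f_\beta\leq^*p$. So $p$ is an upper bound for $\vec f$.

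Thus $\vec f$ has an exact upper bound $g$ with $\cf(g(n))>\omega$ for almost all $n$. By Lemma \ref{values}, $\cf(g(n))\leq\lambda$ for almost all $n$. If $\lambda$ is not good, then, since $\lambda<\aleph_\omega$, there are an infinite $A\subseteq\omega$ and an uncountable $\theta<\lambda$ such that $\cf(g(n))=\theta$ for all $n\in A$. For $n\in A$, let $\langle h_i(n)\mid i<\theta\rangle$ be increasing and cofinal in $g(n)$, and let $h_i(n)=0$ for $n\notin A$. Since $\theta<\lambda$, there is a single $\alpha$ with $h_i<^*f_\alpha$ for all $i<\theta$. Since $\theta>\omega$, there is $i<\theta$ such that $f_\alpha(n)<h_i(n)$ for almost all $n\in A$. This is a contradiction.

The last assertion follows from Lemma \ref{values}.
\end{proof}

The following theorem brings down to $\omega_3$ conclusions that are known in ZFC at $\omega_4$. The arguments connecting good points to its last two parts are standard (see \cite{cummings} and \cite{sharonviale}).

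\begin{theorem}\label{three}
Suppose $\Rm(\omega_3,\omega)$ holds. (By Theorem \ref{core}, this is the case if $\THyp(\omega)$ fails, and hence under Chang's Conjecture.) Let $\mu$ be a singular cardinal of countable cofinality.
\begin{enumerate}
\item There is no transitive, normal, uniform $\omega$-covering matrix for $\omega_3$.
\item If $\vec f$ is a scale for $\mu$, then there is a club $C\subseteq\mu^+$ such that every $\delta\in C$ of cofinality $\omega_3$ is good for $\vec f$.
\item $(\mu^+,\mu)\twoheadrightarrow(\aleph_3,\aleph_2)$ fails.
\item There is no inner model of ZFC in which $\omega_3^V$ is the successor of a singular cardinal of countable cofinality.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Given such a matrix, let $f_\gamma(n)=\otp(D(n,\gamma))$. If $\alpha\in D(n,\gamma)$ and $m\geq n$, then $D(m,\alpha)\subseteq D(m,\gamma)\cap\alpha$ and $\alpha\in D(m,\gamma)$, so $f_\alpha(m)<f_\gamma(m)$. Hence $\vec f$ is $<^*$-increasing and, by uniformity, club-bounded. By normality, the $f_\gamma$ take at most $\aleph_2$ values in all. This contradicts Lemma \ref{good}.

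(2) For each $\gamma<\mu^+$ of uncountable cofinality, fix a club $E_\gamma\subseteq\gamma$ and an ordinal $\bar\gamma$ witnessing club-boundedness. Let $C$ be the club of ordinals closed under $\gamma\mapsto\bar\gamma$. Suppose $\delta\in C$ and $\cf(\delta)=\omega_3$, and let $\langle\delta_i\mid i<\omega_3\rangle$ be increasing, continuous and cofinal in $\delta$. If $\cf(i)>\omega$, then $\{j<i\mid\delta_j\in E_{\delta_i}\}$ is a club in $i$. It follows that $\langle f_{\delta_i}\mid i<\omega_3\rangle$ is club-bounded. By Lemma \ref{good}, $\delta$ is good for $\vec f$.

(3) Fix a scale $\vec f$, a club $C$ as in (2), and injections $\psi_\beta:\beta\to\mu$ for $\beta<\mu^+$. If the relation held, there would be $M\subseteq\mu^+$ with $\omega\subseteq M$, $|M|=\aleph_3$ and $|M\cap\mu|=\aleph_2$ that is closed under the maps
\[
(\alpha,n)\mapsto f_\alpha(n),\qquad(\alpha,\beta)\mapsto\psi_\beta(\alpha),\qquad\alpha\mapsto\min(C\setminus(\alpha+1)).
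\]
Then $\otp(M)=\omega_3$ and $\sup(M)\in C$, so $\sup(M)$ is good. This contradicts Lemma \ref{values} with $Y=M\cap\mu$.

(4) Suppose $\omega_3^V=(\nu^+)^N$, where $\nu$ is singular of countable cofinality in the inner model $N$. A scale for $\nu$ in $N$ is club-bounded in $N$, and hence in $V$. It has length $\omega_3$ and takes its values in $\nu$, contradicting Lemma \ref{good}.
\end{proof}

\section{Clubs and Squares}

We now turn to $\omega_2$. By Lemma \ref{good}, a club-bounded sequence of length $\omega_2$ in ${}^\omega\omega$ refutes $\Rm(\omega_2,\omega)$. Sequences of this kind are known to be consistent relative to large cardinals. Larson and Lambie-Hanson \cite{larson} obtained one by a variation of $\mathbb P_{\max}$, and Asper\'o's problem in \cite{asperokaragila} concerns their possible lengths. We need such a sequence together with Chang's Conjecture, and also together with $\square_{\omega_1}$, so we give a construction that allows either.

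The following instance of the pigeonhole principle will be used twice.

\begin{lemma}\label{pigeon}
Suppose $U_0,\dots,U_k$ have pairwise finite intersections. In any family of pairwise disjoint $k$-element sets, only finitely many members meet all of $U_0,\dots,U_k$.
\end{lemma}

\begin{proof}
A $k$-element set meeting all of them contains a point that lies in two of them, and there are only finitely many such points.
\end{proof}

Let $\mathcal A$ be a family of at most $\aleph_1$ countable subsets of $\omega_1$ with pairwise finite intersections. We use a variant of Baumgartner's forcing for adding a club with finite conditions \cite{baumgartner}. Conditions in $\mathbb P_{\mathcal A}$ are triples $p=(c^p,I^p,F^p)$ such that:
\begin{itemize}
\item $c^p$ is a finite subset of $\omega_1$;
\item $I^p$ is a finite set of intervals $(\alpha,\beta]$ with $\alpha<\beta<\omega_1$, each disjoint from $c^p$;
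\item $F^p$ is a finite subset of $\mathcal A$.
\end{itemize}
We let $q\leq p$ if each coordinate of $q$ contains the corresponding coordinate of $p$ and $c^q\setminus c^p$ is disjoint from $\bigcup F^p$. Note that $|\mathbb P_{\mathcal A}|=\aleph_1$.

For $A\in\mathcal A$ and $0<\alpha<\omega_1$, each of the requirements $A\in F^p$, $c^p\not\subseteq\alpha$ and $\alpha\in c^p\cup\bigcup I^p$ defines a dense set. If a filter $G$ meets these $\aleph_1$ dense sets, then $\bigcup_{p\in G}c^p$ is a club in $\omega_1$ that has finite intersection with every member of $\mathcal A$.

\begin{lemma}\label{proper}
$\mathbb P_{\mathcal A}$ is proper.
\end{lemma}

\begin{proof}
Let $M$ be a countable elementary submodel of a large $H(\chi)$ with $\mathcal A\in M$. Let $p\in\mathbb P_{\mathcal A}\cap M$ and $\delta=M\cap\omega_1$. Every member of $\mathcal A\cap M$ is a subset of $\delta$, so $p^*=(c^p\cup\{\delta\},I^p,F^p)$ extends $p$. We show that $p^*$ is $M$-generic. Let $\Delta\in M$ be dense, and let $q\leq p^*$ be in $\Delta$. We must find a member of $\Delta\cap M$ compatible with $q$.

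Let $\bar q=(c^q\cap M,I^q\cap M,F^q\cap M)$ and $k=|c^q\setminus\delta|\geq1$. Then $\bar q\in M$ and $q\leq\bar q$. For each $\alpha<\delta$, the condition $q$ shows that there is $r\in\Delta$ below $\bar q$ such that $c^r\setminus c^{\bar q}$ is a $k$-element set above $\alpha$. By elementarity, this holds for all $\alpha<\omega_1$. So $M$ contains a sequence $\langle r_i\mid i<\omega_1\rangle$ of members of $\Delta$ below $\bar q$ such that the sets $t_i=c^{r_i}\setminus c^{\bar q}$ are pairwise disjoint and have size $k$.

\begin{claim}
There is $\alpha<\omega_1$ such that, for every finite $F\subseteq\mathcal A$, some $t_i$ with $i<\alpha$ is disjoint from $\bigcup F$.
\end{claim}

\begin{proof}
Otherwise, choose for each $\alpha<\omega_1$ a finite $F_\alpha\subseteq\mathcal A$ whose union meets $t_i$ for all $i<\alpha$. Find an uncountable $Z\subseteq\omega_1$ such that $\langle F_\alpha\mid\alpha\in Z\rangle$ is a $\Delta$-system with root $R$. Since $\bigcup R$ is countable, there is a countably infinite $J\subseteq\omega_1$ such that $t_i\cap\bigcup R=\emptyset$ for all $i\in J$. Take $k+1$ elements $\alpha$ of $Z$ above $\sup(J)$. The corresponding sets $\bigcup(F_\alpha\setminus R)$ have pairwise finite intersections, and each meets $t_i$ for all $i\in J$. This contradicts Lemma \ref{pigeon}.
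\end{proof}

By elementarity, there is such an $\alpha$ below $\delta$. Choose $i<\alpha$ with $t_i\cap\bigcup F^q=\emptyset$, and let $r=r_i\in\Delta\cap M$. Since $\delta\in c^q$, every interval in $I^q$ either belongs to $I^{\bar q}$ or lies above $\delta$. Also, $c^r$ and the members of $I^r$ and $F^r$ are subsets of $\delta$, and $c^q\cap\delta\subseteq c^r$. It follows that the coordinatewise union of $q$ and $r$ is a condition extending both.
\end{proof}

\begin{definition}
An \emph{almost disjoint club sequence} is a sequence $\langle E_\gamma\mid\gamma\in S^{\omega_2}_{\omega_1}\rangle$ such that each $E_\gamma\subseteq S^{\omega_2}_\omega$ is a club in $\gamma$ and $E_\beta\cap E_\gamma$ is finite whenever $\beta\neq\gamma$.
\end{definition}

\begin{proposition}\label{adclubs}
\begin{enumerate}
\item PFA implies that there is an almost disjoint club sequence.
\item If CH holds, then there is an almost disjoint club sequence in some cardinal-preserving forcing extension.
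\end{enumerate}
\end{proposition}

\begin{proof}
We choose $E_\gamma$ by recursion on $\gamma$. Fix a club $C\subseteq\gamma$ of order type $\omega_1$ consisting of ordinals of cofinality $\omega$, and identify $C$ with $\omega_1$. The sets $E_\beta\cap C$ for $\beta<\gamma$ are countable and have pairwise finite intersections. Let $\mathcal A$ be the family of these sets.

For (1), obtain $E_\gamma\subseteq C$ by applying PFA to $\mathbb P_{\mathcal A}$. For (2), use a countable support iteration of length $\omega_2$ that adds $E_\gamma$ by forcing with $\mathbb P_{\mathcal A}$ at stage $\gamma$. Under CH, such an iteration of proper posets of size $\aleph_1$ is proper and has the $\aleph_2$-c.c.\ (see \cite{abraham}).
\end{proof}

Next we add the functions, by a variant of Hechler's forcing for adding a $<^*$-increasing sequence \cite{hechler}.

\begin{lemma}\label{ccc}
Let $\langle E_\gamma\mid\gamma\in S^{\omega_2}_{\omega_1}\rangle$ be an almost disjoint club sequence. There is a c.c.c.\ poset adding a sequence $\langle g_\alpha\mid\alpha<\omega_2\rangle$ in ${}^\omega\omega$ such that:
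\begin{enumerate}
\item[(a)] if $\alpha<\beta$, then $g_\alpha(n)+n<g_\beta(n)$ for almost all $n$;
\item[(b)] if $\alpha\in E_\gamma$, then $g_\alpha(n)\leq g_\gamma(n)$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
A condition $q$ consists of a finite $F^q\subseteq\omega_2$, a number $m^q<\omega$, and functions $g^q_\alpha:m^q\to\omega$ for $\alpha\in F^q$ that satisfy (b). We let $r\leq q$ if:
\begin{itemize}
\item $F^r\supseteq F^q$, $m^r\geq m^q$, and $g^r_\alpha\supseteq g^q_\alpha$ for all $\alpha\in F^q$;
\item $g^r_\alpha(n)+n<g^r_\beta(n)$ whenever $\alpha<\beta$ are in $F^q$ and $m^q\leq n<m^r$.
\end{itemize}
We can always increase $m^q$, by choosing new values that grow quickly along $F^q$. We can also add any ordinal $\alpha$ to $F^q$. If $\cf(\alpha)=\omega_1$, we take $g_\alpha$ pointwise above the existing functions, and otherwise we take it to be identically $0$. So the generic sequence satisfies (a) and (b).

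Now let $\langle q_i\mid i<\omega_1\rangle$ be conditions. We may assume that the sets $F^{q_i}$ form a $\Delta$-system with root $R$, that the $q_i$ have the same $m^{q_i}$ and agree on $R$, and that the sets $t_i=F^{q_i}\setminus R$ all have size $k$. The sets
\[
U_i=\bigcup\{E_\gamma\mid\gamma\in t_i\cap S^{\omega_2}_{\omega_1}\}
\]
have pairwise finite intersections. If $i\neq j$ and $t_i\cap U_j=t_j\cap U_i=\emptyset$, then the union of $q_i$ and $q_j$ is a common extension. It therefore suffices to find such a pair.

Only countably many ordinals belong to two of the sets $U_i$ with $i<\omega$. So there is a set $J\subseteq\omega_1\setminus\omega$ of size $k+1$ such that no $t_j$ with $j\in J$ contains one of these ordinals. Each such $t_j$ meets at most $k$ of the sets $U_i$ with $i<\omega$. Thus, for almost all $i<\omega$, we have $t_j\cap U_i=\emptyset$ for every $j\in J$. By Lemma \ref{pigeon}, for almost all $i<\omega$ there is $j\in J$ with $t_i\cap U_j=\emptyset$. This gives the desired pair.
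\end{proof}

We can now show that, in Theorem \ref{core} with $\kappa=\omega$, the cardinal $\omega_3$ cannot be lowered.

\begin{theorem}\label{sharp}
If MM holds, then there is a c.c.c.\ forcing extension in which Chang's Conjecture holds and $\Rm(\omega_2,\omega)$ fails.
\end{theorem}

\begin{proof}
MM implies PFA and Chang's Conjecture \cite{fms}. Force as in Lemma \ref{ccc}, using the sequence given by Proposition \ref{adclubs}(1). Since the forcing is c.c.c., Chang's Conjecture is preserved. The generic sequence is club-bounded and takes its values in $\omega$, so $\Rm(\omega_2,\omega)$ fails by Lemma \ref{good}.
\end{proof}

To turn the functions $g_\alpha$ into a covering matrix, we use Todorcevic's walks \cite{todorcevic}. Let $\langle C_\alpha\mid\alpha<\omega_2\rangle$ be a $\square_{\omega_1}$-sequence, extended by setting $C_{\alpha+1}=\{\alpha\}$. For $\xi\leq\beta<\omega_2$, define $\rho_2(\xi,\beta)$ by $\rho_2(\beta,\beta)=0$ and
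\[
\rho_2(\xi,\beta)=\rho_2(\xi,\min(C_\beta\setminus\xi))+1\qquad(\xi<\beta).
\]
The following properties are standard, and we include the short proofs. Exponentiation here is ordinal exponentiation.

\begin{lemma}\label{walks}
Let $\alpha<\beta<\omega_2$.
\begin{enumerate}
\item For $k<\omega$, the set $\{\xi\leq\beta\mid\rho_2(\xi,\beta)\leq k\}$ has order type at most $\omega_1^k+1$.
\item If $\alpha\in C'_\beta$, then $\rho_2(\xi,\beta)=\rho_2(\xi,\alpha)$ for all $\xi<\alpha$.
\item There is $d<\omega$ such that $|\rho_2(\xi,\alpha)-\rho_2(\xi,\beta)|\leq d$ for all $\xi\leq\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use induction on $k$. Divide the $\xi<\beta$ with $\rho_2(\xi,\beta)\leq k+1$ according to the value of $\min(C_\beta\setminus\xi)$. This gives consecutive pieces, indexed by an ordinal at most $\omega_1$, each of order type at most $\omega_1^k+1$. Their union has order type at most $\omega_1^{k+1}$.

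Part (2) holds because $C_\alpha=C_\beta\cap\alpha$.

For (3), use induction on $\beta$. Let $\bar\alpha$ be the largest element of $C'_\beta\cup\{0\}$ that is at most $\alpha$. If $\xi<\bar\alpha$, then $\rho_2(\xi,\beta)=\rho_2(\xi,\bar\alpha)$. If $\bar\alpha\leq\xi\leq\alpha$, then $\rho_2(\xi,\beta)=\rho_2(\xi,\eta)+1$, where $\eta=\min(C_\beta\setminus\xi)<\beta$ takes only finitely many values. Apply the induction hypothesis to compare $\alpha$ with $\bar\alpha$ and with each of these values.
\end{proof}

\begin{proposition}\label{matrix}
Suppose $\square_{\omega_1}$ holds and $\langle g_\alpha\mid\alpha<\omega_2\rangle$ satisfies (a) and (b) of Lemma \ref{ccc} for some clubs $E_\gamma\subseteq\gamma$, $\gamma\in S^{\omega_2}_{\omega_1}$. Then there is a transitive, normal, uniform $\omega$-covering matrix for $\omega_2$.
\end{proposition}

\begin{proof}
Write each $\gamma<\omega_2$ as $\omega\cdot\gamma^*+j(\gamma)$ with $j(\gamma)<\omega$. For $m<j(\gamma)$, let $Q(m,\gamma)=\emptyset$. For $m\geq j(\gamma)$, let
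\[
Q(m,\gamma)=\{\xi<\gamma\mid\rho_2(\xi^*,\gamma^*)\leq g_{\gamma^*}(m)+1\}.
\]
Now define
\[
D(n,\gamma)=\{\xi<\gamma\mid\{\xi\}\cup Q(m,\xi)\subseteq Q(m,\gamma)\text{ for all }m\geq n\}.
\]
It is immediate that $D(n,\gamma)$ increases with $n$ and that transitivity holds. Since $D(n,\gamma)\subseteq Q(n,\gamma)$, Lemma \ref{walks}(1) gives $\otp(D(n,\gamma))<\omega_1^\omega$, so normality holds.

We next show that $\gamma=\bigcup_{n<\omega}D(n,\gamma)$. If $\xi<\gamma$ and $\xi^*=\gamma^*$, then $\xi\in D(j(\gamma),\gamma)$. For $\alpha<\beta<\omega_2$, take $d$ as in Lemma \ref{walks}(3). By (a), there is $n(\alpha,\beta)<\omega$ such that $g_\alpha(m)+d\leq g_\beta(m)$ for all $m\geq n(\alpha,\beta)$. Then, whenever $\xi^*=\alpha$ and $\gamma^*=\beta$,
\begin{equation}\label{incl}
\{\xi\}\cup Q(m,\xi)\subseteq Q(m,\gamma)\quad\text{for all }m\geq\max\{n(\alpha,\beta),j(\gamma)\}.
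\end{equation}
So we have a covering matrix. For uniformity, let $\gamma=\omega\cdot\beta$ be a limit ordinal. We show that $D(0,\gamma)$ contains a club in $\gamma$.

{\bf Case 1: $\cf(\beta)=\omega_1$.} Let $\alpha\in E_\beta\cap C'_\beta$ and $\xi=\omega\cdot\alpha$. Since $\rho_2(\alpha,\beta)=1$, we have $\xi\in Q(m,\gamma)$ for all $m$. By (b) and Lemma \ref{walks}(2), $Q(m,\xi)\subseteq Q(m,\gamma)$ for all $m$. So $\xi\in D(0,\gamma)$, and the ordinals $\xi$ of this form make up a club in $\gamma$.

{\bf Case 2: $\cf(\beta)\neq\omega_1$.} Here $\cf(\gamma)=\omega$, so it suffices to show that $D(0,\gamma)$ is unbounded in $\gamma$. Let $\alpha\in C_\beta$, let $j\geq n(\alpha,\beta)$, and let $\xi=\omega\cdot\alpha+j$. For $m\geq j$, (\ref{incl}) applies. For $m<j$, we have $Q(m,\xi)=\emptyset$, and $\xi\in Q(m,\gamma)$ because $\rho_2(\alpha,\beta)=1$. So $\xi\in D(0,\gamma)$, and the ordinals $\xi$ of this form are unbounded in $\gamma$.
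\end{proof}

\begin{theorem}
If ZFC is consistent, then so is ZFC together with the existence of a transitive, normal, uniform $\omega$-covering matrix for $\omega_2$.
\end{theorem}

\begin{proof}
Start in $L$. Force as in Proposition \ref{adclubs}(2) and then as in Lemma \ref{ccc}. Cardinals are preserved, so $\square_{\omega_1}$ still holds, and Proposition \ref{matrix} applies.
\end{proof}

The diagram below collects our results for $\kappa=\omega$. Each plain arrow is a ZFC implication, and the crossed arrow is Theorem \ref{sharp}.

\[
\begin{tikzpicture}[x=4.1cm, y=1.6cm, every node/.style={align=center}]
\node (cc) at (0,3) {Chang's Conjecture};
\node (sat) at (2,3) {$\omega_2$-saturated\\ideal on $\omega_1$};
\node (th) at (1,2.1) {$\neg\THyp(\omega)$};
\node (r2) at (0,1.5) {$\Rm(\omega_2,\omega)$};
\node (r3) at (1,1.2) {$\Rm(\omega_3,\omega)$};
\node (b) at (0,0) {$\cf([\aleph_\omega]^{\aleph_0},\subseteq)<\aleph_{\omega_3}$};
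\node (g) at (1,0) {almost all points of\\cofinality $\omega_3$ are good};
\node (m) at (2,0) {no transitive, normal,\\uniform $\omega$-covering\\matrix for $\omega_3$};
\path
(cc) edge [->] (th)
(sat) edge [->] (th)
(cc) edge [->] node[strike out, draw, -]{} (r2)
(th) edge [->] (r3)
(r3) edge [->] (b)
(r3) edge [->] (g)
(r3) edge [->] (m);
\end{tikzpicture}
\]

\end{document}
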